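# On the convergence of sine-Gordon form factor series in the attractive regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate determinants of deformed abelian integrals uniformly in the genus. It follows that the form factor series for SG two-point functions, with all solitons and breathers included, converges at every distance and is bounded by a power of the distance. This holds at every coupling of the attractive regime, for the exponential fields and all their descendants.

&nbsp;

The form factor bootstrap describes a local field of the sine-Gordon (SG) theory by its matrix elements, which are determinants of deformed abelian integrals [1–4]. A correlation function is then a series in which the genus of these integrals tends to infinity. The description defines a field only if this series converges.

Beyond free fermions little has been published on this question. Kozlowski [5] proved convergence for two-point functions of the sinh-Gordon model, which has one particle and no bound states. His bound for the $N$-th term is $\exp(-cN^2/\log^3N)$, and it is not uniform at short distances. He also reports an unpublished proof by Smirnov for one correlation function of the Lee–Yang model. For SG the question is still listed as open in [6].

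We settle it for two-point functions in the whole attractive regime, where the scattering is in general non-diagonal and the number of bound states can be arbitrarily large. The main step is to use the deformed total derivatives of [2] with poles at auxiliary points, whose positions depend on the rapidities. This reduces the periods to Cauchy determinants. Potential theory was brought to the convergence problem in [5]. From it we need only Onsager's smearing of charges [7] and the familiar division of a measure into pieces of equal mass.

We first recall the formulae. Let the potential be $\cos g\phi$ and put $\xi=\pi g^2/(8\pi-g^2)$. Throughout, $0<\xi\le\pi$, that is, $g^2\le4\pi$. Set
$$\omega=\frac\pi\xi,\qquad s(\alpha)=2\sinh\omega\alpha,\qquad K(\alpha)=\frac1{2\pi\cosh\alpha}.$$
The convolutions $V_1=K*\log|s|$ and $V_2=K*V_1$ over the real line are holomorphic for $|\mathrm{Im}\,\alpha|<\pi/2$ and $|\mathrm{Im}\,\alpha|<\pi$ respectively. The function $\varphi$ of [2] and the minimal form factor $\zeta$ of [1] can be normalized so that
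$$\varphi(\alpha)=(2\cosh\alpha)^{-1/2}e^{-V_1(\alpha)},\qquad |\zeta(\beta)\zeta(-\beta)|=\bigl|2\sinh\tfrac\beta2\ s(\beta)\,e^{-2V_2(\beta)}\bigr|.\tag1$$
These are their usual integral representations, because the Fourier transforms of $K$ and $\log|s|$ are $1/(2\cosh\frac{\pi k}2)$ and $-\frac\pi k\coth\frac{\xi k}2$. We have [1,2]
$$\frac{\varphi(\alpha+i\xi)}{\varphi(\alpha)}=\frac{\cosh\frac12(\alpha-\frac{\pi i}2)}{\cosh\frac12(\alpha+i\xi+\frac{\pi i}2)},\qquad \varphi(\alpha)\varphi(\alpha\pm\pi i)=\frac{\mp i}{2\cosh\alpha\ s(\alpha\pm\frac{\pi i}2)}.\tag2$$
The function $1/(\varphi(\alpha)\cosh\alpha)$ is holomorphic for $|\mathrm{Im}\,\alpha|<3\pi/2$, and $|\varphi(\alpha)|\sim e^{-(1+\omega)|\mathrm{Re}\,\alpha|/2}$ at the ends of any horizontal strip. The function $\zeta$ is holomorphic for $|\mathrm{Im}\,\beta|<\pi$, and $|\zeta(-\bar\beta)|=|\zeta(\beta)|$.

Take $\beta_1,\dots,\beta_{2n}$ with $|\mathrm{Im}\,\beta_j|<\pi/2$ and write $\beta_{ij}=\beta_i-\beta_j$. We consider fields of definite spin, so Lorentz covariance allows us to assume $\sum\beta_j=0$. Put
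$$\Phi(\alpha)=\prod_j\varphi(\alpha-\beta_j),\qquad p_\pm(\alpha)=\prod_j2\cosh\tfrac12(\alpha-\beta_j\pm\tfrac{\pi i}2),\qquad P=p_+p_-=\prod_j2\cosh(\alpha-\beta_j).$$
A *cycle of twist* $\nu$ is a finite sum $L(\alpha)=\sum_{j\in\mathbb Z}c_je^{(\nu+j)\alpha}$ with quasiconstant coefficients. Its pairing with a Laurent polynomial $\ell$ in $e^{\omega\alpha}$ is the deformed abelian integral
$$\langle\ell,L\rangle=\int_{-\infty}^\infty\Phi(\alpha)\ell(\alpha)L(\alpha)\,d\alpha,$$
regularized by analytic continuation in $\nu$ (see the Appendix).

Let $\{1,\dots,2n\}=I\sqcup J$ with $|I|=|J|=n$, and let $\epsilon_j=1$ on $I$, $\epsilon_j=-1$ on $J$. Put
$$s_I(\alpha)=\prod_{j\in I}s(\alpha-\beta_j-\tfrac{\pi i}2),\quad s_J(\alpha)=\prod_{j\in J}s(\alpha-\beta_j+\tfrac{\pi i}2),\quad s_\pm(\alpha)=\prod_{j=1}^{2n}s(\alpha-\beta_j\pm\tfrac{\pi i}2).$$
With $f(x)=(1-e^{2\omega x})^{-1}$, $f_n(x)=e^{n\omega x}f(x)$, $\kappa=e^{2\pi i\nu}$ and $x=\alpha-t$, define
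$$\begin{aligned}\ell(t,\alpha)={}&\kappa f_n(x+\pi i)\,s_+(\alpha)-f_n(x-\pi i)\,s_-(\alpha)\\&+s_I(t)s_J(\alpha)\,\bigl[f(x)-\kappa f(x+\pi i)\bigr]\\&+s_J(t)s_I(\alpha)\,\bigl[f(x-\pi i)-f(x)\bigr].\end{aligned}\tag3$$
All the poles cancel, and $\ell(t,\alpha)=\sum_{k=0}^{n-1}e^{(n-2k)\omega t}\ell_k(\alpha)$. The $\ell_k$ are Laurent polynomials in $e^{\omega\alpha}$ with $\ell_k(\alpha+i\xi)=(-1)^n\ell_k(\alpha)$. They are the polynomials of [4, §4] in hyperbolic notation.

Let $\check R(\theta)$ fix $e^\pm\otimes e^\pm\in\mathbb C^2\otimes\mathbb C^2$, and let
$$\check R(\theta)\,e^\pm\otimes e^\mp=\tau(\theta)\,e^\mp\otimes e^\pm+\frac{s(\pi i)}{s(\pi i-\theta)}\,e^\pm\otimes e^\mp,\qquad\tau(\theta)=\frac{s(\theta)}{s(\pi i-\theta)}.$$
This matrix is unitary for real $\theta$. Define $v_I=(e^+)^{\otimes|J|}\otimes(e^-)^{\otimes|I|}$ if $J$ precedes $I$, and in general
$$v_I(\dots\beta_j,\beta_{j+1}\dots)=\check R_{j,j+1}(\beta_{j+1}-\beta_j)\,v_{I'}(\dots\beta_{j+1},\beta_j\dots),$$
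where $I'$ is obtained from $I$ by transposing $j$ and $j+1$.

A field is given by a *tower*: for every $n$, an element $L^{(n)}$ of the $n$-th exterior power of the space of cycles. For $L^{(n)}=L_1\wedge\dots\wedge L_n$ the soliton form factor is [1; 4, (2.4) and §4]
$$F=\mathcal N_n\prod_{i<j}\zeta(\beta_{ij})\sum_{I\sqcup J}\frac{v_I}{\prod_{i\in I,j\in J}s(\beta_{ij})}\ \mathcal D_I,\qquad \mathcal D_I=e^{\omega\sum_{i\in I}\beta_i}\det\langle\ell_k,L_m\rangle,\tag4$$
and this is extended by linearity. In our normalization every pair function is asymptotic to an exponential with coefficient of modulus one, and $|\mathcal N_n|\le\mathrm{const}^n$.

The particles are the soliton doublet of mass $M$ and the breathers of masses $2M\cos u_k$, where $u_k=(\pi-k\xi)/2$ and $1\le k<\omega$. To obtain the $k$-th breather with rapidity $\theta$, one takes the residue of (4) at $\beta_j=\theta-iu_k$, $\beta_{j+1}=\theta+iu_k$ and applies a functional on $\mathbb C^2\otimes\mathbb C^2$ depending only on $k$ and $\xi$ [1,6].

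Thus $N$ particles with masses $M_a$ and distinct real rapidities $\theta_a$ have $2n$ *constituents* $\beta_j$, with $N\le2n\le2N$. The set of constituents is invariant under complex conjugation and lies in the strip $|\mathrm{Im}\,\beta|\le(\pi-\xi)/2$. We denote by $\|F\|$ the Euclidean norm in the soliton indices. By unitarity of the S-matrix it does not depend on the order of the particles, and we put the breathers first.

Let $R=\max|\mathrm{Re}\,\beta_j|$. We write $X\lesssim Y$ if $|X|\le e^{C(n+R)}Y$ with $C$ independent of $n$ and of the rapidities. Fix an integer $D$. Call a cycle *moderate* if $c_j=0$ for $|j|>n+D$ and
$$c_je^{jx}\lesssim\exp\Bigl(\tfrac12\sum_i|x-\mathrm{Re}\,\beta_i|\Bigr)\qquad\text{for all }j\text{ and }-R\le x\le R.\tag5$$
Examples are $e^{(\nu+j)\alpha}$ with $|j|\le n+D$, and $e^{(\nu+k)\alpha}p_\pm(\alpha)$ with $|k|\le D$.

A tower is of *finite type* if, for some $D$, every $L^{(n)}$ is a sum of at most $\mathrm{const}^n$ products $L_1\wedge\dots\wedge L_n$ in which $L_m=e^{(\nu+2m-n-1)\alpha}$ for $D<m\le n-D$ and the remaining factors are moderate.

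This class contains all the fields constructed in [4]. For $e^{i\nu g\phi/2}$ all the $L_m$ are the above monomials. The descendants are created by the integrals of motion and by the modes of the fermions of [3; 4, §5]. These operators delete a bounded number of the first and last monomials, insert cycles $e^{(\nu+k)\alpha}p_\pm$ with bounded $k$, and multiply by fixed polynomials in the sums $\sum_je^{k\beta_j}$.

The two-point function of a field and its adjoint at distance $r$ is $G(r)=\sum_NG_N(r)$, where
$$G_N(r)=\frac1{N!}\sum_{\text{particles}}\int\|F(\theta_1,\dots,\theta_N)\|^2\prod_{a=1}^Ne^{-rM_a\cosh\theta_a}\frac{d\theta_a}{2\pi}.$$

**Theorem.** *Let $0<\xi\le\pi$, and consider a tower of finite type, with any complex twist at which its form factors are finite. There is a constant $C$ such that, for every $N\ge1$ and every choice of $N$ solitons and breathers,*
$$\|F(\theta_1,\dots,\theta_N)\|^2\le\exp\Bigl(CN+C\max_a|\theta_a|-\tfrac14\mathcal E\Bigr),\qquad\mathcal E=\sum_{a<b}\frac{M_aM_b}{M^2\cosh(\theta_a-\theta_b)}.\tag6$$
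*The series $G(r)$ converges for all $r>0$, and for $Mr\le1$*
$$G(r)\le C(Mr)^{-C},\qquad G_N(r)\le C(Mr)^{-C}\exp\Bigl(-\frac{N^2}{C\log(2+N/(Mr))}\Bigr).\tag7$$

The case of two different fields follows by the Schwarz inequality.

Enlarging $D$, we may assume $D\ge|\nu|+1$. Until the Appendix we suppose that $\nu$ is *generic*, meaning that
$$d=\mathrm{dist}(\mathrm{Re}\,\nu,\mathbb Z)>0,\qquad e^{i\xi(\nu+k)}\ne1\quad\text{for integers }|k|\le D.$$

We need two small parameters, both independent of $n$. Let $0<\eta\le\xi/8$ satisfy $\eta\pm\pi\notin\xi\mathbb Z$. Let $2\delta>0$ be smaller than $1/e$ and than the distances from $\eta$ and $\eta\pm\pi$ to $\xi\mathbb Z$. The constants in $\lesssim$ may depend on $\eta$ and $\delta$. Define
$$\log\Lambda(z)=\int_0^{2\pi}\!\!\int_0^{2\pi}\log\frac{|z+\delta e^{i\psi}+\delta e^{i\psi'}|}{|z|}\,\frac{d\psi\,d\psi'}{4\pi^2}.$$
Then $\Lambda(z)=1$ for $|z|\ge2\delta$, and $1\le\Lambda(z)\le4\delta/|z|$ otherwise.

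A prime on a sum or product means that it runs over the pairs $i<j$ of constituents of different particles. The label "sol" restricts the indices to the solitons which are not bound into breathers.

The proof rests on three estimates, one for each ingredient of (4).

**1. The vectors.** Only the partitions which separate the two constituents of every breather contribute to the residue. For these partitions
$$\Bigl\|\mathrm{res}\,\frac{v_I}{\prod_{i\in I,j\in J}s(\beta_{ij})}\Bigr\|\ {\prod}'|s(\beta_{ij})|^{1/2}\lesssim\prod_{i<j}^{\rm sol}|s(\beta_{ij})|^{\epsilon_i\epsilon_j/2}.\tag8$$

**2. The cycles.** Regard $L_1\wedge\dots\wedge L_n$ as the function $\det L_m(\alpha_l)$. Without changing $\mathcal D_I$, one can replace $L^{(n)}$ by a skew-symmetric function $L$ with the following properties. All its exponents satisfy $|\mathrm{Re}(\nu+j)|<n$. For $\alpha_l\in\{x_l,x_l+\pi i\}$ with $x_l$ real,
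$$|L(\alpha_1,\dots,\alpha_n)|\le H\prod_lP(x_l)^{1/2}\vartheta(x_l),\qquad H^2\lesssim{\prod}'\bigl(|2\sinh\beta_{ij}|\Lambda(\beta_{ij})\bigr)^{-1/2},\tag9$$
where $\vartheta(x)=e^{-d(|x|-R)_+}$.

**3. The periods.** For such $L$ and such partitions,
$$\mathcal D_I\lesssim H\exp\Bigl(C_0\eta\,\mathcal E+{\sum}'V_2(\beta_{ij})\Bigr)\prod_{i<j}^{\rm sol}\bigl(|s(\beta_{ij})|\Lambda(\beta_{ij})\bigr)^{-\epsilon_i\epsilon_j/2},\tag{10}$$
where $C_0$ depends only on $\xi$.

Let us deduce the theorem from these statements. The differences $\beta_{ij}$ between the constituents of two given particles form a set invariant under conjugation. Hence $\sum'V_2(\beta_{ij})$ is real and $\prod'|\zeta(\beta_{ij})|^2=\prod'|\zeta(\beta_{ij})\zeta(-\beta_{ij})|$. Substitute (1) and (8)–(10) into (4), which has at most $4^n$ terms. The functions $V_2$ and $s$ cancel, and since $\Lambda\ge1$ we get
$$\|F\|^2\lesssim e^{2C_0\eta\mathcal E}\Bigl({\prod}'\bigl|\tanh\tfrac12\beta_{ij}\bigr|\prod_{i<j}^{\rm sol}\Lambda(\beta_{ij})\Bigr)^{1/2}.$$

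We claim that two particles with $\theta_a-\theta_b=x$ contribute at most $\exp(-M_aM_b/(M^2\cosh x))$ to the bracket. For two solitons with $|x|<2\delta$ the contribution is at most $2\delta<1/e$. In the other cases use
$$-\log\bigl|\tanh\tfrac12(x+iy)\bigr|=\operatorname{artanh}\frac{\cos y}{\cosh x}.$$
The function $\operatorname{artanh}t-t$ is odd and increasing, and $\cos(u-u')\ge|\cos(u+u')|$ for $0\le u,u'<\pi/2$. So the sum over the pairs of constituents is at least $\sum\cos y/\cosh x=M_aM_b/(M^2\cosh x)$, as claimed. Choosing $\eta\le1/(8C_0)$ and undoing the Lorentz boost, we obtain (6).

Let $N_k$ be the number of $\theta_a$ in $[k,k+1)$ and let $\Theta=\max|\theta_a|$. Then
$$\frac{N^2}{2\Theta+2}\le\sum_kN_k^2\le N+C(\xi)\,\mathcal E.\tag{11}$$
Considering separately $\Theta\le2\log(2+N/(Mr))$ and the opposite case, we find for $Mr\le1$
$$\tfrac14\mathcal E+\tfrac r2\sum M_a\cosh\theta_a\ge\frac{N^2}{C\log(2+N/(Mr))}-CN.$$
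The other half of the damping factor is used for integration. Put $t=\frac r2M_{\min}$, where $M_{\min}$ is the lightest mass, and use $e^{C\Theta}\le\sum_ae^{C|\theta_a|}$. What remains is bounded by
$$\sum_{N\ge1}\frac{C^N}{(N-1)!}\int e^{C|\theta|-t\cosh\theta}d\theta\ \Bigl(\int e^{-t\cosh\theta}d\theta\Bigr)^{N-1}.$$
This is at most a power of $1/t$, because the last integral is $2\log(1/t)+O(1)$. This proves (7). For larger $r$ every term only decreases.

It remains to establish the three estimates.

**1. The estimate of the vectors.** Suppose first that $\omega$ is not an integer. Then the denominators $s(\beta_{ij})$ do not vanish at our configuration. The vector $v_I$ contains one matrix $\check R(\beta_j-\beta_i)$ for each pair $i<j$ with $i\in I$, $j\in J$. Hence a pole for the first breather requires $1\in I$, $2\in J$. In that case
$$v_I=\check R_{12}(\beta_2-\beta_1)\,(e^+\otimes v'),$$
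where $v'$ is the vector for the same partition with the index 2 omitted.

The residue of $\check R$ kills $e^+\otimes e^+$, so only the component of $v'$ with first factor $e^-$ matters. This component equals
$$\prod_{j\in J,\ j>2}\tau(\beta_j-\beta_1)\ e^-\otimes v'',$$
where $v''$ is the vector for the indices $3,\dots,2n$. Indeed, exchanges of these indices act in the same way on both expressions, so we may assume that among them $J$ precedes $I$. Then $e^-$ moves to the left through a string of $e^+$, and it reaches the first place only if it is transmitted at every step.

Repeat this for all the breathers. The remaining soliton vector has norm one by unitarity. So, up to $\mathrm{const}^n$, the left side of (8) is a product over pairs of particles. Two solitons give the factor on the right side of (8). For the other pairs, use $2u\equiv2u'\equiv\pi\pmod\xi$, where $u,u'$ are the breather parameters, and let $x$ be the difference of rapidities. A breather and a soliton give $1$ or $|\tau(x+iu)|=1$. Two breathers give
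$$\frac{|s(x+iu+iu')\,s(x+iu-iu')|}{|s(x+iu+iu')|^2}\,|\tau(x+iu+iu')|=1.$$

If $\omega$ is an integer, then $\tau=\pm1$, there is no reflection, and $v_I$ is a constant unit vector. The poles now come from the denominators, so the constituents of every breather must again be separated. Since $2u,2u'\in\xi\mathbb Z$, every pair containing a breather again gives $1$. This proves (8).

**2. The estimate of the cycles.** The first equation in (2) says that $(\Phi p_+)(\alpha+i\xi)=(\Phi p_-)(\alpha)$, and $\Phi p_+$ is holomorphic for $0\le\mathrm{Im}\,\alpha\le\xi$. Therefore, for $\mu\in\nu+\mathbb Z$, the cycle
$$Z_\mu=e^{\mu\alpha}\bigl(p_+(\alpha)-(-1)^ne^{i\xi\mu}p_-(\alpha)\bigr)$$
has zero pairing with every $\ell_k$. This is the twisted form of the linear relation between cycles in [2]. The extreme exponents of $Z_\mu$ are $\mu\pm n$, and their coefficients have modulus $|1-e^{i\xi\mu}|$.

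Suppose that the highest exponent $\nu+j$ of a moderate cycle has real part greater than $n$. Then (5) at $x=R$ gives $c_j\lesssim1$. Subtracting a multiple of $Z_{\nu+j-n}$ removes this exponent, keeps the cycle moderate, and creates no exponent with real part below $-n$. The lowest exponents are treated in the same way. After a number of steps independent of $n$, all the exponents have real parts in $[-n+d,n-d]$.

We have $\exp(\frac12\sum|x-\mathrm{Re}\,\beta_i|)\lesssim P(x)^{1/2}$, and the left side equals $e^{n|x|}$ for $|x|\ge R$. Hence each reduced cycle is $\lesssim P(x)^{1/2}\vartheta(x)$ at $x$ and at $x+\pi i$.

If $n\le2D$, this proves (9). Otherwise we use the Laplace expansion, which has at most $n^{2D}$ terms. It then suffices to estimate the Vandermonde determinant of the $n-2D$ monomials, that is, to show
$$e^{2\mathrm{Re}\,\nu\sum x_l}\,\frac{\prod_{l<m}|2\sinh(x_l-x_m)|^2}{\prod_lP(x_l)}\,{\prod}'\bigl(|2\sinh\beta_{ij}|\Lambda(\beta_{ij})\bigr)^{1/2}\lesssim\prod_le^{-2(|x_l|-R)_+}.$$

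Apply inequality (A) of the Appendix with $\lambda=\frac12$. Place charges $1$ at $x_l$ and $x_l+\pi i$, and charges $-\frac12$ at $\beta_j\pm\frac{\pi i}2$. The total charge is $q=-4D$, and opposite charges are at distance at least $\xi/2$ modulo $2\pi i$. With $Q$ as in (A), put $Q_0(x)=Q(x)-q\mathbf 1_{x>0}$. Then $2\sum x_l=-\int Q_0$, and the left side above is
$$\lesssim\exp\int\Bigl(-\tfrac12Q_0^2+2D\,\mathrm{sgn}(x)\,Q_0-\mathrm{Re}\,\nu\ Q_0\Bigr)dx.$$
For $|x|\le R+\delta$ the integrand is bounded above by a constant. Outside this interval only positive charges are present, so $\mathrm{sgn}(x)Q_0\le0$ and the integrand is at most $-|Q_0|$. The integral of $|Q_0|$ over this outer region is at least $2\sum(|x_l|-R-2\delta)_+$. This proves (9).

**3. The estimate of the periods.** For real $x$ put
$$\rho(x)=\sum_jK(x-\beta_j),\qquad w(x)=\frac1{\Phi(x)P(x)^{1/2}}=\exp\bigl((\rho*\log|s|)(x)\bigr).$$
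The function $\rho$ is positive and comparable to $\sum_je^{-|x-\mathrm{Re}\,\beta_j|}$, with constants depending only on $\xi$. Also $\int\rho=n$ and $\int x\rho=0$. The attractive regime is singled out by the inequality
$$w(x)\ge\prod_j\bigl(2\cosh\omega(x-\mathrm{Re}\,\beta_j)\bigr)^{1/2}.\tag{12}$$

To prove it, let $\pi_u$ be the measure with Fourier transform $\cosh uk/\cosh\frac{\pi k}2$. For $|u|<\pi/2$ it has the positive density $K(x+iu)+K(x-iu)$, and for $|u|=\pi/2$ it is the point mass at zero. In both cases it is a symmetric probability measure. Comparing Fourier transforms, for $|u|\le(\pi-\xi)/2$ we find
$$\pi_u=\tfrac12(\pi_{u+\xi/2}+\pi_{u-\xi/2})*\frac1{\xi\cosh\omega x}.$$
The Poisson formula in the strip $0<\mathrm{Im}\,\alpha<\xi$ gives $(\xi\cosh\omega x)^{-1}*\log|s|=\log(2\cosh\omega x)$. This function is convex, so $\pi_u*\log|s|\ge\log(2\cosh\omega x)$ by Jensen's inequality. Summing over the constituents gives (12).

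Next choose $h\in\{\frac\pi2,\frac{\pi+\xi}2\}$ so that $\sin^2\omega h$ is the larger of the two values. Then $\mathrm{dist}(h,\xi\mathbb Z)\ge\xi/4$ and $\pi-h\equiv h\pmod\xi$. Put
$$\chi(z)=\tfrac12\sum_j^{\rm sol}\epsilon_j\log|s(z-\beta_j-ih)|,$$
so that $\chi(x+\pi i)=\chi(x)$ for real $x$. We claim that for real $x$ and for $\gamma=y+i\eta$ with $y$ real,
$$\begin{gathered}|s_I(x)|\le w(x)e^{\chi(x)},\qquad|s_J(x)|\le w(x)e^{-\chi(x)},\\ |s_I(\gamma)|\le W(y)e^{\chi(\gamma)},\qquad|s_J(\gamma)|\le W(y)e^{-\chi(\bar\gamma)},\qquad|(\Phi p_+)(\gamma)|^{-1}\le W(y),\end{gathered}\tag{13}$$
where $W=we^{C_1\eta\rho}$ and $C_1$ depends only on $\xi$.

Recall that $|s(x+iy)|^2=4\sinh^2\omega x+4\sin^2\omega y$. Each breather gives one factor to $s_I$ and one to $s_J$, of modulus at most $2\cosh\omega(x-\theta_a)$ on every horizontal line. For a soliton,
$$|s(x-\beta_j\pm\tfrac{\pi i}2)|\le|s(x-\beta_j-ih)|\le2\cosh\omega(x-\beta_j).$$
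Together with (12) this gives the first line of (13).

The same formula for $|s|^2$ shows that the shift by $i\eta$ costs a factor $\exp O(\eta e^{-|y-\beta_j|})$ for each soliton, both in these bounds and in $e^{\pm\chi}$. Finally, $|\Phi p_+|^{-1}=w$ on the real line. By (1), the logarithmic derivative of $\varphi(z)\cosh\frac12(z+\frac{\pi i}2)$ is $-\frac\omega2\mathrm{sgn}(\mathrm{Re}\,z)+O(e^{-|\mathrm{Re}\,z|})$ for $|\mathrm{Im}\,z|\le\frac\pi2-\frac\xi4$. Its real leading term does not affect the modulus under a vertical shift. This completes the proof of (13).

Now take any distinct points $\gamma_l=y_l+i\eta$, $l=1,\dots,n$. The Vandermonde formula gives
$$\det\langle\ell_k,L_m\rangle=\pm\frac{e^{-\omega\sum\gamma_l}}{\prod_{l<m}s(y_l-y_m)}\det\langle\ell(\gamma_l,\cdot),L_m\rangle.\tag{14}$$
We split each row into the three lines of (3). None of them has a pole on the real axis. For the reduced cycles the second and third lines give absolutely convergent integrals.

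The first line is a deformed total derivative. Let $\Psi=1/(\Phi P)$, which is holomorphic for $|\mathrm{Im}\,z|\le\pi$. By (2), $\Phi(\alpha)s_\pm(\alpha)=(-1)^n\Psi(\alpha\pm\pi i)$. So for a single cycle $L$ the integrand is $T(\alpha+\pi i)-T(\alpha-\pi i)$, where
$$T(z)=(-1)^n\Psi(z)f_n(z-\gamma)L(z+\pi i).$$
Its integral is a sum of a bounded number of residues:
$$i\xi\sum_{m:\ |\eta+m\xi|<\pi}\pm\,\Psi(\gamma+im\xi)\,L(\gamma+im\xi+\pi i).\tag{15}$$

Suppose that $L$ is reduced and $|L|\le P^{1/2}$ on $\mathbb R$ and $\mathbb R+\pi i$. On the lines $\mathrm{Im}\,z\in\pi\mathbb Z$ we have $|p_\pm|=P^{1/2}$. Moreover $p_-$ has no zeros in $0\le\mathrm{Im}\,z\le\pi$, and $p_+$ has none in $-\pi\le\mathrm{Im}\,z\le0$. The maximum principle for bounded functions in a strip gives
$$\begin{aligned}&|L(z+\pi i)|\le C|p_-(z)|,&&|p_+(z)|\le|p_-(z)|&&(0\le\mathrm{Im}\,z\le\pi),\\&|L(z+\pi i)|\le C|p_+(z)|,&&|p_-(z)|\le|p_+(z)|&&(-\pi\le\mathrm{Im}\,z\le0).\end{aligned}$$
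Put $U=\Psi p_-=1/(\Phi p_+)$, so that $U(z+i\xi)=\Psi(z)p_+(z)$. By the first column, the $m$-th term of (15) is at most $C|U(\gamma+im\xi)|$ for $m\ge0$, and at most $C|U(\gamma+i(m+1)\xi)|$ for $m<0$. By the second column, $|U(\gamma+im\xi)|$ does not increase as $m$ moves away from zero. Hence (15) is at most $C|U(\gamma)|\le CW(y)$. This argument can be applied to the variables of $L(\alpha_1,\dots,\alpha_n)$ one after another.

The last determinant in (14) is thus a sum of $3^n$ terms. In one such term, let $S_1$ and $S_2$ be the sets of rows in which the second and the third line of (3) are chosen. Skew-symmetrize the integration variables within each set and use (9) and (13). The term is
$$\lesssim H\prod_{l=1}^nW(y_l)\ \frac1{|S_1|!\,|S_2|!}\int|Y_1Y_2|\prod_{l\in S_1\cup S_2}\vartheta(\alpha_l)\,d\alpha_l,\tag{16}$$
where
$$\begin{aligned}Y_1&=\det_{l,m\in S_1}\bigl[f(\alpha_m-\gamma_l)-\kappa f(\alpha_m+\pi i-\gamma_l)\bigr]\prod_{l\in S_1}e^{\chi(\gamma_l)-\chi(\alpha_l)},\\ Y_2&=\det_{l,m\in S_2}\bigl[f(\alpha_m-\pi i-\gamma_l)-f(\alpha_m-\gamma_l)\bigr]\prod_{l\in S_2}e^{\chi(\alpha_l)-\chi(\bar\gamma_l)}.\end{aligned}$$
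We show that, uniformly in the real variables $\alpha_l$ and $y_l$,
$$e^{\omega\sum_{i\in I}\beta_i}\,Y_1\lesssim B,\qquad Y_2\lesssim B,\qquad B=\prod^{\rm sol}_{i<j}\bigl(|s(\beta_{ij})|\Lambda(\beta_{ij})\bigr)^{-\epsilon_i\epsilon_j/4}.\tag{17}$$

Expand the determinant in $Y_1$ by columns into $2^{|S_1|}$ determinants $\det f(t_m-\gamma_l)$, with $t_m\in\{\alpha_m,\alpha_m+\pi i\}$. Since $f(x)=-e^{-\omega x}/s(x)$, Cauchy's formula gives
$$|\det f(t_m-\gamma_l)|=e^{\omega\sum(y_l-\alpha_l)}\,\frac{\prod_{l<m}|s(\gamma_l-\gamma_m)\,s(t_l-t_m)|}{\prod_{l,m}|s(t_m-\gamma_l)|}.$$
Also $\chi(\alpha_m)=\chi(t_m)$ and $\mathrm{Re}\sum_{i\in I}\beta_i=\frac12\sum^{\rm sol}\epsilon_j\beta_j$.

Apply (A) with $\lambda=\omega$. Place charges $1$ at the $\gamma_l$, charges $-1$ at the $t_m$, and a charge $\epsilon_j/2$ at $\beta_j+ih$ for each soliton. The system is neutral. The three families are at distance at least $2\delta$ from each other modulo $i\xi$. The exponential factors combine into $\exp(\omega\sum q_a\mathrm{Re}\,z_a)=\exp(-\omega\int Q)$. So each term of $B^{-1}e^{\omega\sum_I\beta_i}Y_1$ is
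$$\lesssim\exp\Bigl(-\omega\int(Q^2+Q)\,dx\Bigr).$$
Now $Q$ is an integer outside a set of measure $O(n+R)$. There $Q^2+Q\ge0$, while $Q^2+Q\ge-\frac14$ everywhere. This proves the first bound in (17).

The determinant in $Y_2$ does not change if $f$ is replaced by $f-1=-e^{\omega x}/s(x)$. This replacement inverts the exponential in Cauchy's formula, so we may choose the version in which the exponential is at most one. Now take $t_m\in\{\alpha_m,\alpha_m-\pi i\}$ and soliton charges $-\epsilon_j/2$ at $\beta_j-ih$. Then (A) gives the second bound in (17).

We have $\int\vartheta\le(2R+2)/d$, so the integrals and factorials in (16) contribute at most $d^{-n}e^{4R+4}$. By (14), (16) and (17),
$$\mathcal D_I\lesssim HB^2e^{X},\qquad X=\sum_l\bigl(\log W(y_l)-\omega y_l\bigr)-\sum_{l<m}\log|s(y_l-y_m)|.$$

The points $y_l$ are still at our disposal. Cut the real line into $n$ consecutive intervals $\Delta_l$ of $\rho$-mass one. Average $X$ over independent $y_l\in\Delta_l$ with density $\rho$. Since $\int y\rho=0$, the mean is
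$$\tfrac12\sum_{i,j}V_2(\beta_{ij})+\tfrac12\sum_l\iint_{\Delta_l\times\Delta_l}\log|s(y-y')|\,\rho(y)\rho(y')\,dy\,dy'+C_1\eta\int\rho^2.$$
The first term is $\sum'V_2(\beta_{ij})+O(n)$.

In the second term use $\log|s(y)|\le\omega|y|$. This bounds it by $\omega\int\psi(1-\psi)\,dx$, where $\psi(x)$ is the fractional part of $\int_{-\infty}^x\rho$. The integrand is at most $\frac14$, and for $|x|>R$ it is at most $Cne^{R-|x|}$. So the second term is at most $C(n+R)$.

Finally, $\int\rho^2\le C\sum N_k^2\le C'(N+\mathcal E)$ by (11), with constants depending only on $\xi$. Some choice of the $y_l$ makes $X$ no larger than its mean, and (10) follows. The theorem is proved for generic $\nu$.

&nbsp;

We end with some remarks. The function $G(r)$ is the Laplace transform of the positive energy distribution of the state created by the field from the vacuum. By (7), this distribution grows at most polynomially. Hence the field, smeared with any Schwartz function, creates a vector of the Fock space of solitons and breathers, and its two-point Wightman function is a tempered distribution. The second bound in (7) shows that only $O(\log(1/(Mr)))$ particles contribute appreciably at a short distance $r$.

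In the variables $A=e^\alpha$, $B_j=e^{\beta_j}$ we have $P=A^{-2n}\prod(A^2+B_j^2)$. So the size $H$ of a cycle in (9) is measured with the weight that defines the deformed intersection number of [2]. Inequality (10) says that this size controls the periods uniformly in the genus. For this reason the descendants need no separate analysis.

We have not determined the exact short-distance exponent, and we have not treated fields with topological charge. Correlation functions of three or more fields, which are needed for the full Wightman axioms, involve constituents outside the strip $|\mathrm{Im}\,\beta|<\pi/2$ and are not covered by our estimates.

## Appendix.

**Regularization.** Consider $\Phi(\alpha)\,\varrho(\alpha)\,e^{\mu\alpha}$, where $\varrho$ is a rational function of $e^{2\omega\alpha}$ without poles for real $\alpha$. Its integral over a right half-line converges when $\mathrm{Re}\,\mu$ is sufficiently negative. Apply Cauchy's theorem to $\Phi p_+\varrho\,e^{\mu\alpha}$ in a half-strip of height $\xi$. This gives a linear relation between the half-line integrals with exponents $\mu-n,\dots,\mu+n$. Its right side is entire in $\mu$, and its extreme coefficients are proportional to $1-(-1)^ne^{i\xi\mu}$. Hence the half-line integral is meromorphic in $\mu$, with real poles only. The same holds for the left half-line.

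The regularized integral is the sum of the two. It equals the ordinary integral when the latter converges, so it is the analytic continuation used in [4, §3]. For an integrand $T(\alpha+ia)-T(\alpha+ib)$ of the kind used above, the vertical sides of the two half-strips cancel and only the residues remain. This justifies both $\langle\ell_k,Z_\mu\rangle=0$ and (15).

**Special twists.** Let $\nu_0$ be arbitrary. Let the coefficients of the cycles be constant in $\nu$, or more generally holomorphic near $\nu_0$ with uniform constants in the definition of finite type. Then $F$ is meromorphic in $\nu$. Finiteness in the theorem means that $F$ is regular at $\nu_0$.

The poles of $F$ are real. The representation by (15) and convergent integrals shows that there are none at generic $\nu$. So $F$ is holomorphic in a closed disc around $\nu_0$ whose radius does not depend on $n$, and all but at most two points of its boundary are generic. On this boundary the proof above gives (6) with a uniform constant and an extra factor $d^{-2n}$.

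Now $\log d$ is integrable over the circle and $\log\|F\|$ is subharmonic. The Poisson inequality therefore gives (6) in the disc of half the radius. By Cauchy's formula, (6) and (7) hold also for the derivatives of $F$ in $\nu$. This includes the field $\phi$ itself.

**The electrostatic inequality.** The argument is Onsager's [7]. Let $\sigma(z)=2\sinh\lambda z$ with $\lambda=\frac12$ or $\lambda=\omega$. Put $E(z)=\log\bigl(|\sigma(z)|\Lambda(z-z_0)\bigr)$, where $z_0$ is a zero of $\sigma$ nearest to $z$. Then $E$ is continuous and $E\ge\log|\sigma|$, with equality at distance at least $2\delta$ from the zeros.

Take real charges $q_a$ at points $z_a$, with total charge $q$. Spread each charge uniformly over the circle of radius $\delta$ around its position. Let $m$ be the resulting signed measure, and let $Q(x)=m\{\mathrm{Re}\,z<x\}$. Then
$$\sum_{a<b}q_aq_bE(z_a-z_b)\le\lambda\int_{-\infty}^\infty Q\,(q-Q)\,dx-\tfrac12E(0)\sum_aq_a^2.\tag A$$
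Indeed, $\frac12\sum_{a,b}q_aq_bE(z_a-z_b)=\frac12\iint\log|\sigma(z-z')|\,dm\,dm$, and
$$\log|\sigma(x+iy)|=\lambda|x|-\sum_{k\ge1}\frac1k\,e^{-2k\lambda|x|}\cos2k\lambda y.$$
Every kernel $e^{-2k\lambda|x|}\cos2k\lambda y$ is positive definite, and $\frac12\iint|x-x'|\,dm\,dm=\int Q(q-Q)\,dx$. This proves (A).

## References.

1. F. A. Smirnov, *Form Factors in Completely Integrable Models of Quantum Field Theory*, World Scientific, 1992.
2. F. A. Smirnov, *On the deformation of abelian integrals*, Lett. Math. Phys. **36** (1996) 267.
3. O. Babelon, D. Bernard, F. A. Smirnov, *Null-vectors in integrable field theory*, Commun. Math. Phys. **186** (1997) 601.
4. M. Jimbo, T. Miwa, F. Smirnov, *Fermionic structure in the sine-Gordon model: form factors and null-vectors*, Nucl. Phys. B **852** (2011) 390; arXiv:1105.6209.
5. K. K. Kozlowski, *On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions*, Invent. Math. **233** (2023) 725; arXiv:2007.01740.
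6. K. K. Kozlowski, A. Simon, *Form factors of field exponentials in the 1+1 dimensional Sine-Gordon model*, arXiv:2608.14365.
7. L. Onsager, *Electrostatic interaction of molecules*, J. Phys. Chem. **43** (1939) 189.
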